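\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\en}{\mathcal E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\less}{\lesssim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}

\title{A two-sided Kahane--Salem--Zygmund inequality\\ on $\ell_p$ balls}
\author{Claude}
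\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We determine the order of the expected supremum of a random homogeneous
polynomial over the unit ball of complex $\ell_p^n$, for every $0<p<\infty$.
The coefficients are arbitrary and are multiplied by independent signs or
Gaussian variables. The answer is the sum of two entropy quantities: the
largest Dudley sum of a torus in the ball, and the Sudakov functional of the
ball. The constants depend on $p$, but on neither the dimension nor the degree.
This extends the Marcus--Pisier theorem from the polydisc to $\ell_p$ balls,
and it covers injective norms of random tensors of arbitrary order. The proof
localizes the supremum by geometric means and the three lines theorem, and
then chains over supports chosen by a greedy rule. Examples show that both
terms, the homogeneity assumption, and the dependence on $p$ are necessary.
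\end{abstract}

\section{Setting and main estimate}
Let $\Lambda\subset\{0,1,2,\ldots\}^n$ be finite, let
$(a_\alpha)_{\alpha\in\Lambda}$ be complex numbers, and let $(\xi_\alpha)$ be
either independent symmetric signs or independent standard Gaussian variables.
Put
\[
 f(z)=\sum_{\alpha\in\Lambda}a_\alpha\xi_\alpha z^\alpha,\qquad
 X(t)=\sum_{\alpha\in\Lambda}\xi_\alpha t_\alpha,\qquad
 N_k(t)=\Big\lVert\sum_{\alpha\in\Lambda}\xi_\alpha|t_\alpha|
        \Big\rVert_{L_{2^k}}
\]
for $z\in\CC^n$, $t\in\CC^\Lambda$, and $k\ge0$. The norms $N_k$ are explicit.
In the Gaussian case $N_k(t)\asymp2^{k/2}\norm t_2$. For signs, by \cite{Hi},
\[
 N_k(t)\asymp\sum_{l\le2^k}t_l^*
   +2^{k/2}\Big(\sum_{l>2^k}(t_l^*)^2\Big)^{1/2},
\]
where a star denotes the decreasing rearrangement of the moduli, extended by
zeros.

Let $e_k(T,N)$ be the infimum of all $\varepsilon$ such that $T$ is covered by
$2^{2^k}$ balls of the norm $N$ with radius $\varepsilon$ and centers in $T$.
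For the Euclidean norm we write $e_k(T)$. The torus $\TT^n$ acts on
$\CC^\Lambda$ by $(\theta t)_\alpha=\theta^\alpha t_\alpha$. For a bounded set
$T\subset\CC^\Lambda$ invariant under this action, define
\begin{equation}\label{eq:DS}
 D(T)=\sup_{t\in T}\Big(\norm t_2+\sum_{k\ge0}2^{k/2}e_k(\TT^nt)\Big),
 \qquad
 S(T)=\sup_{k\ge0}e_k(T,N_k).
\end{equation}
Finally, $B_p^n=\{z\in\CC^n:\sum_i|z_i|^p\le1\}$.

\begin{theorem}[Two-sided bound]\label{thm:main}
Let $0<p<\infty$, let $f$ be homogeneous of degree $d\ge1$, and put
$T=\{(a_\alpha z^\alpha)_\alpha:z\in B_p^n\}$. Then
\begin{equation}\label{eq:main}
 c\,\big(D(T)+S(T)\big)\le\E\sup_{z\in B_p^n}|f(z)|
 \le C_p\big(D(T)+S(T)\big),
\end{equation}
where $c>0$ is absolute and $C_p$ depends only on $p$.

The same holds on a product $B_{q_1}^{n_1}\times\cdots\times B_{q_b}^{n_b}$
with $0<q_j<\infty$, if $f$ is homogeneous of positive degree in each block of
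variables. The upper constant then depends only on the set
$\{q_1,\ldots,q_b\}$, and not on the number of blocks.
\end{theorem}

The problem of estimating such suprema goes back to Salem and Zygmund
\cite{SZ} and Kahane \cite{Ka}. On the polydisc it was solved by Marcus and
Pisier \cite{MP}, and there the answer is $D(T)$ alone. On $\ell_p$ balls,
upper bounds were proved by Boas \cite{Bo}, Bayart \cite{Ba}, and Defant and
Masty\l o \cite{DM}, among others. They are not two-sided for general
coefficients. Fernique's theorem on vector-valued random Fourier series,
extended to signs by Bednorz and Lata\l a \cite{BL}, separates the phases of
$z$ from its moduli. It leaves a nonstationary process indexed by the moduli.
The majorizing measure and Bernoulli theorems describe such a process through
an optimal chain, whereas \eqref{eq:main} involves only covering numbers.

The closest two-sided results concern multilinear forms. Gaussian matrices
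were treated in \cite{LvHY} for the spectral norm, in \cite{LS,BMM} for
$\ell_p\to\ell_q$ norms with $p\le2\le q$, and in \cite{PT} for the other
exponents. For the spectral norm with random signs, see \cite{LSw,Sp}. Dai and
Wang \cite{DW}, sharpening \cite{Boe}, treated Gaussian tensors on Euclidean
balls, with constants depending on the order. The formulas in these special
cases are more explicit than $S(T)$, and we do not rederive them. To our
knowledge, Theorem~\ref{thm:main} is the first two-sided entropy estimate for
general polynomials at a finite $p$. For tensors with arbitrary coefficients
it adds random signs, all finite exponents, and constants independent of the
order.

We deduce it from a weighted estimate in which the degree does not appear.
Given $p_1,\ldots,p_n\in(0,\infty)$, set
\begin{equation}\label{eq:F}
 \en(z)=\sum_i|z_i|^{p_i},\qquad
 F(z)=\big(a_\alpha z^\alpha e^{-\en(z)}\big)_{\alpha\in\Lambda},\qquad
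 \norm f_\en=\sup_{z\in\CC^n}|f(z)|e^{-\en(z)}.
\end{equation}

\begin{theorem}[Weighted form]\label{thm:weighted}
Let $f$ be arbitrary, and put $W=\E\norm f_\en$, $D=D(F(\CC^n))$, and
$S=S(F(\CC^n))$. Then
\[
 c\,(D+S)\le W\le C(D+S),
\]
where $c>0$ is absolute and $C$ depends only on the set
$\Pi=\{p_1,\ldots,p_n\}$.
\end{theorem}

From Section~\ref{sec:image} on, the constants in $C$ and $\less$ may depend
on $\Pi$. Any further dependence is shown by a subscript. With $R=\sqrt{DW}$,
the upper bound will follow from
\begin{equation}\label{eq:roadmap}
 W\less D+S+\sqrt{WW_+},\qquad W_+\less S+R.
\end{equation}
Here $W_+$, defined in \eqref{eq:Wplus}, measures the supremum over tori
obtained from a fixed one by adding a bounded amount of energy $\en$.

Two devices are taken from Bednorz, Martynek, and Meller
\cite[Section~6]{BMM}. One is the energy identity for coordinatewise geometric
means. The other is to charge the entropies of all levels to a single point,
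which they do by means of van Handel's contraction principle \cite{vH}. The
versions needed here are proved below.

\section{Quoted results and a counting lemma}\label{sec:tools}
All constants in the following list are absolute.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{t:basic} By the contraction principle and Khintchine's inequalities
\cite[Chapter~4]{LeT}, $N_k$ is a norm which is nondecreasing in each
$|t_\alpha|$, and
\[
 \norm{X(t)}_{L_{2^k}}\le2N_k(t),\qquad
 c\norm t_2\le N_k(t)\le2^{k/2}\norm t_2 .
\]
The formulas for $N_k$ above also give $N_{k+1}\le CN_k$.

\item\label{t:MP} The Marcus--Pisier theorem \cite{MP},
\cite[Chapter~13]{LeT} states that
\[
 \E\sup_{\theta\in\TT^n}|X(\theta t)|
 \asymp\norm t_2+\sum_{k\ge0}2^{k/2}e_k(\TT^nt).
\]
Applied to a linear polynomial with coefficients $\psi_i\ge0$, it gives
\begin{equation}\label{eq:box}
 \sum_{k\ge0}2^{k/2}e_k(Z)\le C\sum_i\psi_i
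\end{equation}
for $Z=\prod_i\psi_i\TT$. Taking real parts, we get the same bound for
$Z=\prod_i[-\psi_i,\psi_i]$.

\item\label{t:Sud} Sudakov minoration states that, for every bounded $T$,
\[
 \sup_ke_k(T,N_k)\le C\,\E\sup_{t\in T}|X(t)|.
\]
For signs it is due to Talagrand. In the form of \cite[Theorem~5]{LT}, a set
of at least $e^q$ real vectors whose increments have $L_q$ norm at least $u$
has expected range at least $cu$. Apply this with $q=\max(1,2^{k-1})$ to the
vectors $(\operatorname{Re}t,\operatorname{Im}t)$.

\item\label{t:weak} Strong and weak moments are compared by
\cite[Theorem~8]{LT}:
\[
 \Big\lVert\sup_{t\in T}|X(t)|\Big\rVert_{L_{2^k}}
 \le C\Big(\E\sup_{t\in T}|X(t)|+\sup_{t\in T}N_k(t)\Big).
\]

\item\label{t:union} Suppose that, for each $k\ge0$, we are given at most
$\exp(a2^k)$ nonnegative variables $Y$ with $\norm Y_{L_{2^k}}\le1$. Then the
supremum of all these variables has mean at most $2e^{a+1}$. To see this, sum
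the bounds $\E Y\one_{\{Y>u\}}\le u^{1-2^k}$ with $u=e^{a+1}$.
\end{enumerate}

We also need to count families of sets whose unions grow sublinearly.

\begin{lemma}[Slowly growing unions]\label{lem:count}
Let $0<\gamma\le1/2$ and $N>0$. Let $\mathcal F$ be a family of subsets of a
finite set such that, for every $s\ge1$, the union of any $s$ members has at
most $Ns^{1-\gamma}$ elements. Then $\#\mathcal F\le\exp(C_\gamma N)$.
\end{lemma}
\begin{proof}
Choose $Q_1,Q_2,\ldots\in\mathcal F$ successively, each adding as many new
elements as possible, with repetitions allowed. Put
$\Omega_l=Q_1\cup\cdots\cup Q_{2^l}$. The successive gains are nonincreasing.
Hence, for every $Q\in\mathcal F$,
\[
 \#(Q\setminus\Omega_l)\le2^{-l}\#\Omega_l\le N2^{-\gamma l}.
\]
In particular $Q$ is determined by its intersections with $\Omega_0$ and with
the sets $\Omega_{l+1}\setminus\Omega_l$. For $0<a\le b$, a set of size at
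most $b$ has at most $(eb/a)^a$ subsets of size at most $a$. Taking
$a=N2^{-\gamma l}$ and $b=2^{l+1}a$ gives
\[
 \log\#\mathcal F\le N+N\sum_{l\ge0}(l+2)2^{-\gamma l}.\qedhere
\]
\end{proof}

\section{The weighted image and its radial increments}\label{sec:image}
Until Section~\ref{sec:completion} we work in the setting of
Theorem~\ref{thm:weighted}. We assume that some $a_\alpha$ is nonzero, so that
$D$, $S$, and $W$ are positive and finite. Replacing $a_\alpha$ by
$|a_\alpha|$ preserves $D$ and $S$. By the contraction principle, it changes
$W$ by a factor of at most two. We therefore take $a_\alpha\ge0$. Facts
\ref{t:MP} and \ref{t:Sud} give the lower bound
\begin{equation}\label{eq:lower}
 c\,(D+S)\le W,\qquad\text{and in particular}\qquad D\less R\less W.
\end{equation}
For $\rho\in\R_+^n$, put
\[
 M(\rho)=\sup_{\theta\in\TT^n}|X(\theta F(\rho))|
        =e^{-\en(\rho)}\sup_{|z_i|=\rho_i}|f(z)|.
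\]
Then $M(\rho)\le\norm f_\en$, and $\E M(\rho)\less D$ by \ref{t:MP}. We measure
the distance between moduli by
\[
 h(z,z')^2=\sum_i\big(|z_i|^{p_i/2}-|z_i'|^{p_i/2}\big)^2 .
\]

\begin{lemma}[Geometric means]\label{lem:midpoint}
For $z,z'\in\CC^n$ there is a deterministic $t\in\CC^\Lambda$ such that
\[
 |X(t)|\le e^{-h(z,z')^2/2}\norm f_\en,\qquad
 N_k(F(z)-t)\le N_k(F(z)-F(z'))\quad(k\ge0).
\]
\end{lemma}
\begin{proof}
Let $w$ have the phases of $z$ and the moduli $\sqrt{|z_iz_i'|}$. As in
\cite[Section~6.1]{BMM},
\[
 2\en(w)=\en(z)+\en(z')-h(z,z')^2.
\]
Thus $t=e^{-h(z,z')^2/2}F(w)$ has the phases of $F(z)$ and the moduli
$\sqrt{|F_\alpha(z)F_\alpha(z')|}$. The first claim is immediate. The second
follows from $|a-\sqrt{ab}|\le|a-b|$ for $a,b\ge0$.
\end{proof}

The next estimate holds for each realization of $(\xi_\alpha)$. We write
$ze^{\zeta b}=(z_ie^{\zeta b_i})_i$.

\begin{lemma}[Bounded tilts]\label{lem:tilt}
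Let $z\in\CC^n$ have moduli $\rho$. Let $b\in\R^n$ satisfy
$\norm b_\infty\le m$ and $\sum_i\rho_i^{p_i}b_i^2\le m$. Define
\[
 \phi(\zeta)=f(ze^{\zeta b})
   \exp\Big(-\en(\rho)-\zeta\sum_ip_i\rho_i^{p_i}b_i\Big).
\]
Then, for $|\operatorname{Re}\zeta|\le1$,
\[
 |f(ze^{\zeta b})|e^{-\en(ze^{\zeta b})}\le|\phi(\zeta)|
 \le C_m\sqrt{M(\rho)\norm f_\en}.
\]
\end{lemma}
\begin{proof}
With $s=\operatorname{Re}\zeta$, the middle term equals the left one multiplied
by
\[
 \exp\Big(\sum_i\rho_i^{p_i}\big(e^{sp_ib_i}-1-sp_ib_i\big)\Big).
\]
This factor lies in $[1,C_m]$ for $|s|\le2$, and it equals one for $s=0$. So
the entire function $\phi$ is bounded by $M(\rho)$ on the imaginary axis and
by $C_m\norm f_\en$ on the strip $|s|\le2$. Apply the three lines theorem to
each half of the strip, and use $M(\rho)\le\norm f_\en$.
\end{proof}

Tilts do not reach coordinates which increase by an unbounded factor. These
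are described as follows. Fix a base radius $r\in\R_+^n$, and put
\[
 x_i=r_i^{p_i},\qquad I=\{i:p_ix_i\le1/2\}.
\]
For $y\in\R_+^I$, extended by zero outside $I$, define
\begin{equation}\label{eq:G}
 \rho(y)_i=\max(x_i,y_i)^{1/p_i},\qquad
 G(y)=\big(a_\alpha\rho(y)^\alpha e^{-\en(r)}\big)_{\alpha\in\Lambda}.
\end{equation}
Every coordinate of $G$ is nonnegative and nondecreasing in $y$, and
\begin{equation}\label{eq:GF}
 G(y)=e^{\sigma(y)}F(\rho(y)),\qquad0\le\sigma(y)\le\norm y_1.
\end{equation}
We call $\norm y_1$ the \emph{mass} of $y$. The vector $y$ is \emph{reduced}
if $y_i>x_i$ for all $i\in\supp y$. Let $K_m$ be the set of reduced vectors of
mass at most $m$. All these objects depend on $r$, but no constant below does.
Set
\begin{equation}\label{eq:Wplus}
 W_+=\sup_{r\in\R_+^n}\E\sup_{y\in K_{16},\ \theta\in\TT^n}|X(\theta G(y))|.
\end{equation}

\section{Localization to increments of bounded mass}\label{sec:local}
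\begin{proposition}[Localization]\label{prop:localize}
The first estimate in \eqref{eq:roadmap} holds:
\[
 W\less D+S+\sqrt{WW_+}.
\]
\end{proposition}
This is the combination of the next two lemmas, which concern
\[
 W_0=\sup_{r\in\R_+^n}\E\sup_{h(z,r)\le2}|X(F(z))|.
\]

\begin{lemma}\label{lem:global}
$W\less D+S+W_0$.
\end{lemma}
\begin{proof}
Let $\varepsilon_k=e_k(F(\CC^n),N_k)\le S$. The set $F(\CC^n)$ is infinite,
bounded, and finite-dimensional, so $\varepsilon_k>0$ and
$\varepsilon_k\to0$. Intersecting covers of levels $0,\ldots,k$ gives nested
partitions $\mathcal A_k$ of $\CC^n$ into at most $2^{2^{k+1}}$ cells, whose
images under $F$ have $N_k$-diameter at most $4\varepsilon_k$.

Choose a point $z_A$ in each cell $A\in\mathcal A_k$. Call $A$ \emph{narrow}
if $h(z,z_A)\le2$ for all $z\in A$, and \emph{wide} otherwise. For a wide cell,
Lemma~\ref{lem:midpoint} provides $t_A$ with
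\[
 |X(t_A)|\le e^{-2}\norm f_\en,\qquad N_k(F(z_A)-t_A)\le4S.
\]
Assign to level $k$ the following variables, where $A\in\mathcal A_k$:
\begin{align*}
 &|X(F(z_{A'})-F(z_A))| &&\text{for }A'\in\mathcal A_{k+1},\ A'\subset A,\\
 &|X(F(z_A)-t_A)| &&\text{if $A$ is wide},\\
 &\sup_{z\in A}|X(F(z)-F(z_A))| &&\text{if $A$ is narrow}.
\end{align*}
At level zero, include also the variables $|X(F(z_A))|$. By \ref{t:basic} and
\ref{t:weak}, each variable of level $k$ has $L_{2^k}$ norm at most
$C(D+S+W_0)$. By \ref{t:union}, the supremum $\Xi$ of all of them satisfies
$\E\Xi\less D+S+W_0$.

Fix $z$. If it lies in a narrow cell, take the first such cell. Its parent, if
there is one, is wide. Hence
\[
 |X(F(z))|\le3\Xi+e^{-2}\norm f_\en .
\]
If all cells containing $z$ are wide, then
$|X(F(z_A))|\le\Xi+e^{-2}\norm f_\en$ for each of them, and the same bound
passes to $z$ because $\varepsilon_k\to0$. Therefore
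$(1-e^{-2})\norm f_\en\le3\Xi$.
\end{proof}

\begin{lemma}\label{lem:reduce}
$W_0\less\sqrt{WW_+}$.
\end{lemma}
\begin{proof}
Let $r,\rho\in\R_+^n$ with $h(\rho,r)\le2$. Write $u_i=\rho_i^{p_i/2}$ and
$v_i=r_i^{p_i/2}$, so that $\norm{u-v}_2\le2$. Put
\[
 J=\{i\in I:u_i>2v_i\},\qquad J'=\{i:u_i<v_i/2\}.
\]
Then $\sum_{i\in J}u_i^2\le16$ and $\sum_{i\in J'}v_i^2\le16$. In particular,
the vector $y$ with coordinates $u_i^2$ on $J$ and zero elsewhere belongs to
$K_{16}$.

Let $\rho'$ equal $r$ on $J'$ and $\rho$ elsewhere. The maximum principle
gives $M(\rho)\le e^{16}M(\rho')$. For $i\notin J\cup J'$, either $u_i=v_i=0$
or $1/2\le u_i/v_i\le C$. Here the upper bound for $i\notin I$ follows from
$u_i\le v_i+2$ and $v_i^2>1/(2p_i)$. Thus $\rho'=\rho(y)e^b$, where
$b_i=(2/p_i)\log(u_i/v_i)$ if $i\notin J\cup J'$ and $v_i>0$, and $b_i=0$
otherwise. This vector satisfies
\[
 \norm b_\infty\less1,\qquad
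 \sum_i\rho(y)_i^{p_i}b_i^2=\sum_iv_i^2b_i^2\less\norm{u-v}_2^2\le4 .
\]
Lemma~\ref{lem:tilt} at $\zeta=1$ and \eqref{eq:GF} now give
\[
 M(\rho)^2\less\norm f_\en M(\rho(y))
 \le\norm f_\en\sup_\theta|X(\theta G(y))|.
\]
Take the supremum over $\rho$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Coordinate profiles and their budgets}\label{sec:profiles}
In this and the next two sections the base radius $r$ is fixed. For $i\in I$
and $y\in\R_+^I$, define
\[
 \Phi_i(y)=\Big(\sum_{\alpha:\,\alpha_i>0}G_\alpha(y)^2\Big)^{1/2},\qquad
 b_i(y)=\min\big(1,\sqrt{y_i/x_i}\big),\qquad
 \Psi_i(y)=b_i(y)\Phi_i(y),
\]
with $b_i(y)=1$ if $x_i=0$. All three functions are nondecreasing in $y$.

\begin{lemma}[Profile sum]\label{lem:profile}
If $\norm y_1\le m$, then $\sum_{i\in I}\Psi_i(y)\le C_mR$.
\end{lemma}
\begin{proof}
Write $\rho=\rho(y)$, $q_i=p_i\rho_i^{p_i}$, and
$t^i=((\alpha_i-q_i)F_\alpha(\rho))_\alpha$. Since
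$\rho_i^{p_i}b_i(y)^2=y_i$, Lemma~\ref{lem:tilt} applies to $z=\rho$ and to the
vector with coordinates $\pm b_i(y)$ on $I$ and zero elsewhere, for any choice
of signs. For this vector,
\[
 \phi'(0)=\sum_{i\in I}\pm b_i(y)X(t^i).
\]
The numbers $X(t^i)$ are real. Choosing the signs to match them and using
Cauchy's estimate gives
\[
 \sum_{i\in I}b_i(y)|X(t^i)|\le C_m\sqrt{M(\rho)\norm f_\en}.
\]
After taking expectations, \ref{t:basic} yields
$\sum_ib_i(y)\norm{t^i}_2\le C_mR$.

If $y_i\le x_i$, then $q_i\le1/2$, and so
$\one_{\{\alpha_i>0\}}\le2|\alpha_i-q_i|$. If $y_i>x_i$, then
$\one_{\{\alpha_i>0\}}\le|\alpha_i-q_i|+p_iy_i$. In both cases \eqref{eq:GF}
gives
\[
 \Psi_i(y)\le e^m\big(2b_i(y)\norm{t^i}_2+p_iy_iD\big).
\]
Sum over $i$ and use $D\less R$.
\end{proof}

For $\Delta\subset I$, put $\deg_\Delta\alpha=\sum_{i\in\Delta}\alpha_i/p_i$.
Only finitely many sums of reciprocals of elements of $\Pi$ are smaller than
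one. We may therefore fix $\gamma\in(0,1/4]$, depending only on $\Pi$, such
that
\begin{equation}\label{eq:gap}
 \deg_\Delta\alpha<1\quad\Longrightarrow\quad\deg_\Delta\alpha\le1-2\gamma.
\end{equation}
For $c\in\R_+^I$ and $\eta>0$, define
\begin{equation}\label{eq:lambda}
 \lambda_k(c,\eta)=\sup_{w\ge0,\ \norm w_1\le\eta}\ \sup_{l\ge2^k}\
    2^{k\gamma}l^{1-\gamma}\Psi_l^*(c+w).
\end{equation}
This quantity is finite and nondecreasing in $c$ and $\eta$.

\begin{lemma}[Summing the levels]\label{lem:budget}
If $\norm c_1+\sum_k\eta_k\le m$, then
$\sum_{k\ge0}\lambda_k(c,\eta_k)\le C_mR$.
\end{lemma}
\begin{proof}
For each $k$, choose $w_k$ attaining at least half of the supremum in
\eqref{eq:lambda}. Put $\Psi=\Psi(c+\sum_kw_k)$. By monotonicity,
\[
 \lambda_k(c,\eta_k)\le4\sum_{j\ge k}2^{-\gamma(j-k)}2^j\Psi^*_{2^j}.
\]
Sum over $k$, use $\sum_j2^j\Psi^*_{2^j}\le2\sum_i\Psi_i$, and apply
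Lemma~\ref{lem:profile}.
\end{proof}

\begin{lemma}[Entropy below one radius]\label{lem:solid}
For $c\in K_m$, the set
$Z(c)=\{\theta G(w):\theta\in\TT^n,\ 0\le w\le c\}$ satisfies
\[
 \sup_{t\in Z(c)}\norm t_2+\sum_{k\ge0}2^{k/2}e_k(Z(c))\le C_mR.
\]
\end{lemma}
\begin{proof}
The first term is at most $e^mD$. Let $J=\supp c$. For $0\le w\le c$ we have
$G_\alpha(w)=s^\alpha G_\alpha(c)$, where $s_i\in[0,1]$ on $J$ and $s_i=1$
elsewhere. Let $s'$ correspond in the same way to $w'$. With
$\nu=\sum_{i\in J}\alpha_i$,
\[
 |s^\alpha-s'^\alpha|^2\le\nu^2\sum_{i\in J:\,\alpha_i>0}(s_i-s_i')^2 .
\]
Put $c_i^+=2^{p_i}c_i$. Since $c$ is reduced,
$G_\alpha(c^+)=2^\nu G_\alpha(c)\ge\nu G_\alpha(c)$, and
$\Psi_i(c^+)=\Phi_i(c^+)$ on $J$. Consequently,
\[
 \norm{\theta G(w)-\theta'G(w')}_2
 \le\norm{\theta G(c)-\theta'G(c)}_2
   +\Big(\sum_{i\in J}\Psi_i(c^+)^2(s_i-s_i')^2\Big)^{1/2}.
\]
So $e_{k+1}(Z(c))$ is at most a constant times the sum of $e_k(\TT^nG(c))$ and
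the $k$th entropy number of the box
$\prod_{i\in J}[-\Psi_i(c^+),\Psi_i(c^+)]$. The orbit contributes at most
$e^mD$ to the entropy sum. The box contributes at most $C_mR$, by
\eqref{eq:box} and Lemma~\ref{lem:profile}.
\end{proof}

\section{Small families of coordinate sets}\label{sec:families}
A family of subsets of $I$ is called \emph{$k$-small} if it has at most
$\exp(C2^k)$ members, each with at most $C2^k$ elements. As usual, $C$ depends
only on $\Pi$. We say that $\alpha$ \emph{meets} $J$ if $\alpha_i>0$ for some
$i\in J$. The vector $G_J(y)$ is obtained from $G(y)$ by keeping the
coordinates $\alpha$ which meet $J$ and setting the others to zero.

\begin{proposition}[One level]\label{prop:level}
For every $k\ge0$ and $c\in\R_+^I$ there is a $k$-small family
$\mathcal Q_k(c)$, containing the empty set, with the following property. Let
$y\in K_{16}$ and $\Delta\subset\supp y$, and suppose that $y\le c$ outside
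$\Delta$. Put $\mu=\norm{y\one_\Delta}_1$. Then some $Q\in\mathcal Q_k(c)$
satisfies $Q\subset\Delta$ and
\begin{equation}\label{eq:level}
 N_k\big(G_{\Delta\setminus Q}(y)\big)
 \less\mu(S+R)+\lambda_k\big(c,C(\mu+2^{-k})\big).
\end{equation}
\end{proposition}

Monomials with $\deg_\Delta\alpha\ge1$ are handled by scaling up the
increment $y\one_\Delta$. This produces the factor $\mu$ in front of $S$,
which makes the levels summable. The other monomials are handled by averaging
different increments.

\subsection{From Sudakov covers to coordinate sets}
\begin{lemma}\label{lem:high}
For every $k$ there is a $k$-small family $\mathcal H_k$ such that each
$y\in K_{32}$ has a set $H\in\mathcal H_k$ with
\[
 N_k\big(G_{\supp y\setminus H}(y)\big)\less S+R.
\]
\end{lemma}
\begin{proof}
Cover $F(\CC^n)$ by $2^{2^k}$ balls of $N_k$-radius $2S$, and cut $[0,32]$ into
intervals of length $2^{-k}$. Classify $y\in K_{32}$ by a ball containing
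$F(\rho(y))$ and an interval containing $\sigma(y)$. There are at most
$\exp(C2^k)$ classes. Since $N_k(F(z))\le2^{k/2}D$, any $y,y'$ in the same
class satisfy
\begin{equation}\label{eq:class}
 N_k(G(y)-G(y'))\less S+D.
\end{equation}

Fix a class and a representative $y'$. For $y$ in this class, put
\[
 H(y)=\{i\in\supp y:\Phi_i(y')>2^{-k}R\}.
\]
Take $y^1,\ldots,y^s$ in the class, and let $J$ be the union of their
supports. The vector $w=y'+s^{-1}\sum_jy^j$ has mass at most $64$. The $y^j$
are reduced, so $b_i(w)\ge s^{-1/2}$ on $J$. Lemma~\ref{lem:profile} gives
\begin{equation}\label{eq:sqrt}
 \sum_{i\in J}\Phi_i(y')\le\sqrt s\sum_{i\in I}\Psi_i(w)\less\sqrt s\,R.
\end{equation}
Thus the union of any $s$ sets $H(y)$ has at most $C2^k\sqrt s$ elements. By
Lemma~\ref{lem:count}, these sets form a $k$-small family. The same is true
after collecting them over all classes.

Finally, \eqref{eq:sqrt} with $s=1$ shows that
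\[
 \norm{G_{\supp y\setminus H(y)}(y')}_2^2
 \le\sum_{i\in\supp y\setminus H(y)}\Phi_i(y')^2\less2^{-k}R^2 .
\]
Combine this with \ref{t:basic} and \eqref{eq:class}.
\end{proof}

\subsection{Averaging increments of low degree}
Call $(y,\Delta)$ a \emph{$(c,\eta)$-pair} if $y$ is reduced,
$\Delta\subset\supp y$, $y\le c$ outside $\Delta$, and
$\norm{y\one_\Delta}_1\le\eta$. If $\alpha$ meets $\Delta$, its \emph{leader}
is the index $i\in\Delta$ with $\alpha_i>0$ for which $x_i/y_i$ is smallest.
Ties are broken by the order of the indices.

\begin{lemma}\label{lem:low}
For all $k$, $c$, and $\eta$ there is a $k$-small family with the following
property. For every $(c,\eta)$-pair $(y,\Delta)$, it contains a set
$Q\subset\Delta$ such that the restriction of $G(y)$ to
\[
 \{\alpha:0<\deg_\Delta\alpha<1,\ \text{the leader of $\alpha$ is not in }Q\}
\]
has $N_k$ norm at most $2\lambda_k(c,\eta)$.
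\end{lemma}
\begin{proof}
Write $\lambda=\lambda_k(c,\eta)$. For a given pair and $i\in\Delta$, let
$\varphi_i$ be the Euclidean norm of $G(y)$ restricted to those $\alpha$ which
have leader $i$ and $\deg_\Delta\alpha<1$. We first show that, for $s\ge1$,
\begin{equation}\label{eq:average}
 w\ge s^{-1}y\one_\Delta\quad\Longrightarrow\quad
 \Psi_i(c+w)\ge s^{-(1-2\gamma)}\varphi_i .
\end{equation}
Put $\delta=\max(1/s,x_i/y_i)\le1$, and let $\alpha$ be counted in
$\varphi_i$. By the choice of the leader, $\max(x_j,w_j)\ge\delta y_j$ for
every $j\in\Delta$ with $\alpha_j>0$. Outside $\Delta$ we have $c+w\ge y$.
Hence \eqref{eq:gap} gives $G_\alpha(c+w)\ge\delta^{1-2\gamma}G_\alpha(y)$.
Moreover, since $s\delta\ge1$ and $\gamma\le1/4$,
\[
 b_i(c+w)\ge(s\delta)^{-1/2}\ge(s\delta)^{-(1-2\gamma)}.
\]
Multiplying the two estimates proves \eqref{eq:average}.

Set $Q=\{i\in\Delta:\varphi_i>2^{-k}\lambda\}$. Taking $s=1$ and
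$w=y\one_\Delta$ in \eqref{eq:average} gives
$\varphi_l^*\le\lambda2^{-k\gamma}l^{\gamma-1}$ for $l\ge2^k$. Therefore
\[
 \sum_{i\in\Delta\setminus Q}\varphi_i^2
 \le2^{-k}\lambda^2+\lambda^22^{-2k\gamma}\sum_{l>2^k}l^{2\gamma-2}
 \le3\cdot2^{-k}\lambda^2 .
\]
The asserted norm bound follows from \ref{t:basic}.

It remains to count the sets $Q$. Take $s$ pairs $(y^j,\Delta^j)$, and suppose
that the union of their sets $Q$ has $l\ge2^k$ elements. The average
$w=s^{-1}\sum_jy^j\one_{\Delta^j}$ has mass at most $\eta$. By
\eqref{eq:average} and \eqref{eq:lambda},
\[
 s^{-(1-2\gamma)}2^{-k}\lambda<\Psi_l^*(c+w)
 \le\lambda2^{-k\gamma}l^{\gamma-1}.
\]
This forces $\lambda>0$ and
$(2^{-k}l)^{1-\gamma}<s^{1-2\gamma}\le s^{(1-\gamma)^2}$. So the union always
has at most $2^ks^{1-\gamma}$ elements, and Lemma~\ref{lem:count} applies.
\end{proof}

\subsection{Rounding and repeated removal of leaders}
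We use the following rounding at level $k$. Let $\#Q\le C2^k$, $\eta>0$, and
$\norm{y\one_Q}_1\le\eta$. Denote by $[y]_{Q,\eta,k}$ the vector obtained by
rounding each coordinate of $y\one_Q$ up to a multiple of $2^{-k}\eta$. Then
\begin{equation}\label{eq:round}
 y\one_Q\le[y]_{Q,\eta,k},\qquad\norm{[y]_{Q,\eta,k}}_1\less\eta.
\end{equation}
For fixed $Q$ and $\eta$, the rounded vector is described by $\#Q$ nonnegative
integers with sum at most $2^k+\#Q$. It therefore takes at most $\exp(C2^k)$
values.

\begin{proof}[Proof of Proposition~\ref{prop:level}]
We may assume $\Delta\ne\varnothing$, so that $0<\mu\le16$. Let $\hat y$ be
obtained from $y$ by multiplying its coordinates in $\Delta$ by $16/\mu$. Then
$\hat y\in K_{32}$, and
\[
 G_\alpha(y)\le\frac\mu{16}\,G_\alpha(\hat y)
 \qquad\text{if }\deg_\Delta\alpha\ge1.
\]
Apply Lemma~\ref{lem:high} to $\hat y$, and put $Q^0=H\cap\Delta$. The part of
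$G_{\Delta\setminus Q^0}(y)$ with $\deg_\Delta\alpha\ge1$ has $N_k$ norm at
most $C\mu(S+R)$.

Let $\eta$ be the least multiple of $2^{-k}$ with $\eta\ge\mu$, and let
$L=\lceil\max\Pi\rceil$. Start from $c^1=c$ and $\Delta^1=\Delta$. For
$j=1,\ldots,L$, let $Q^j$ be the set given by Lemma~\ref{lem:low} for the
$(c^j,\eta)$-pair $(y,\Delta^j)$, and put
\[
 \Delta^{j+1}=\Delta^j\setminus Q^j,\qquad
 c^{j+1}=c^j+[y]_{Q^j,\eta,k}.
\]
By \eqref{eq:round}, $(y,\Delta^{j+1})$ is a $(c^{j+1},\eta)$-pair, and
$\lambda_k(c^j,\eta)\le\lambda_k(c,C\eta)$ for all $j\le L$.

Take $Q=Q^0\cup\cdots\cup Q^L$. Suppose that $\alpha$ meets
$\Delta\setminus Q$ and $\deg_\Delta\alpha<1$. Then
$0<\deg_{\Delta^j}\alpha<1$ for every $j$, and $\alpha$ involves fewer than
$L$ indices of $\Delta$. The sets $Q^1,\ldots,Q^L$ are disjoint. So for some
$j$ the leader of $\alpha$ in $\Delta^j$ is not in $Q^j$. By
Lemma~\ref{lem:low}, all such $\alpha$ together contribute at most
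$2L\lambda_k(c,C\eta)$. This proves \eqref{eq:level}.

For fixed $c$, there are at most $\exp(C2^k)$ possibilities for $(Q^0,\eta)$.
Given the earlier choices, the same bound holds for $(Q^j,c^{j+1})$ in each of
the $L$ rounds. The resulting sets $Q$ therefore form a $k$-small family.
\end{proof}

\section{A greedy hierarchy of supports}\label{sec:hierarchy}
\begin{proposition}[Local bound]\label{prop:local}
The second estimate in \eqref{eq:roadmap} holds:
\[
 W_+\less S+R.
\]
\end{proposition}
Fix $k_*$ with $2^{k_*}\ge n$. For $k\ge k_*$ we enlarge $\mathcal Q_k(c)$ to
the family of all subsets of $I$, which is still $k$-small. For each
$y\in K_{16}$, the chain is built in two passes through the levels.

\subsection{Upward pass: allocating the mass}
Start from $P_0=\varnothing$ and $c^{(0)}=0$. Given $P_k$ and $c^{(k)}$,
consider the members of $\mathcal Q_k(c^{(k)})$ which are contained in
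$\supp y\setminus P_k$. Let $U_k$ be one of them for which
$\mu_k=\norm{y\one_{U_k}}_1$ is largest. Let $\eta_k$ be the least positive
multiple of $2^{-k}$ with $\eta_k\ge\mu_k$, and put
\[
 P_{k+1}=P_k\cup U_k,\qquad c^{(k+1)}=c^{(k)}+[y]_{U_k,\eta_k,k}.
\]
Then $c^{(k)}\ge y\one_{P_k}$. For $k>k_*$ we have $P_k=\supp y$, and
$c^{(k)}$ equals a fixed vector $c^{(\infty)}$. The sets $U_k$ are disjoint,
so
\begin{equation}\label{eq:mass}
 \sum_k\mu_k\le16,\qquad\sum_k\eta_k\le18,\qquad\norm{c^{(\infty)}}_1\less1.
\end{equation}
Given $c^{(j)}$, there are at most $\exp(C2^j)$ possibilities for
$c^{(j+1)}$, with $C$ independent of $j$. Hence, as $y$ varies, $c^{(k)}$
takes at most $\prod_{j<k}\exp(C2^j)\le\exp(C2^k)$ values.

\subsection{Downward pass: choosing the truncations}
We now choose sets $Q_k\in\mathcal Q_k(c^{(k)})$ contained in
$\supp y\setminus P_k$, and put $y^{(k)}=y\one_{P_k\cup Q_k}$. Every such
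choice satisfies
\begin{equation}\label{eq:greedy}
 \norm{y\one_{Q_k}}_1\le\mu_k,
\end{equation}
because $Q_k$ was a competitor of $U_k$.

For $k>k_*$ take $Q_k=\varnothing$, so that $y^{(k)}=y$. Let $k\le k_*$, and
suppose that $Q_{k+1}$ has been chosen. Put $\Delta_k=U_k\cup Q_{k+1}$. This
set is disjoint from $P_k$. By \eqref{eq:greedy}, its mass is at most
$\mu_k+\mu_{k+1}$. Outside $\Delta_k$ we have $y^{(k+1)}\le c^{(k)}$. Let
$Q_k\subset\Delta_k$ be the set given by Proposition~\ref{prop:level} for
$c^{(k)}$, $y^{(k+1)}$, and $\Delta_k$.

The vectors $y^{(k)}\le y^{(k+1)}$ differ only on $\Delta_k\setminus Q_k$. So,
coordinatewise,
\[
 0\le G(y^{(k+1)})-G(y^{(k)})\le G_{\Delta_k\setminus Q_k}(y^{(k+1)}).
\]
Using \eqref{eq:level}, \eqref{eq:mass}, and Lemma~\ref{lem:budget}, we obtain
\begin{align}
 \sum_{k\ge0}N_k\big(G(y^{(k+1)})-G(y^{(k)})\big)
 &\less S+R+\sum_{k\ge0}
   \lambda_k\big(c^{(\infty)},C(\mu_k+\mu_{k+1}+2^{-k})\big)\notag\\
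 &\less S+R.\label{eq:increments}
\end{align}

\subsection{Discretizing the phases and the radii}
Put
\[
 \bar c^{(k)}=c^{(k)}+[y]_{Q_k,\eta_k,k},\qquad
 \bar c=c^{(\infty)}+\sum_{k\ge0}[y]_{Q_k,\eta_k,k}.
\]
These roundings are allowed by \eqref{eq:greedy}. Both vectors are reduced,
$y^{(k)}\le\bar c^{(k)}\le\bar c$, and $\norm{\bar c}_1\less1$. As $y$ varies,
$\bar c^{(k)}$ takes at most $\exp(C2^k)$ values. For each value, fix an
optimal Euclidean net of at most $2^{2^k}$ points in the compact set
$Z(\bar c^{(k)})$.

Given $y$ and $\theta$, let $t_k$ be a point of this net nearest to
$\theta G(y^{(k)})$. All the sets $Z(\bar c^{(k)})$ belonging to the same $y$
are contained in $Z(\bar c)$. Therefore Lemma~\ref{lem:solid} gives
\[
 \norm{t_0}_2+\sum_{k\ge0}2^{k/2}\norm{\theta G(y^{(k)})-t_k}_2
 \le\norm{t_0}_2+2\sum_{k\ge0}2^{k/2}e_k(Z(\bar c))\less R.
\]
In particular $t_k\to\theta G(y)$. Together with \eqref{eq:increments} and
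\ref{t:basic}, this yields
\begin{equation}\label{eq:chain}
 N_0(t_0)+\sum_{k\ge0}N_k(t_{k+1}-t_k)\less S+R,
\end{equation}
uniformly in $y$ and $\theta$.

The vector $t_0$ takes boundedly many values, and $t_{k+1}-t_k$ takes at most
$\exp(C2^k)$ values. Let $\Xi$ be the supremum of the ratios
$|X(t_0)|/N_0(t_0)$ and $|X(t_{k+1}-t_k)|/N_k(t_{k+1}-t_k)$ over all $k$ and
all nonzero values. By \ref{t:basic} and \ref{t:union}, $\E\Xi\less1$. By
\eqref{eq:chain}, $|X(\theta G(y))|\less\Xi\,(S+R)$ for all $y$ and $\theta$.
Since $r$ was arbitrary, Proposition~\ref{prop:local} follows.\qed

\section{Completion of the two-sided bounds}\label{sec:completion}
The lower bound in Theorem~\ref{thm:weighted} is \eqref{eq:lower}. For the
upper bound, put $\tau=(D+S)/W$, so that $R\le\sqrt\tau\,W$.
Propositions~\ref{prop:localize} and \ref{prop:local} give
\[
 1\less\tau+\big(\tau+\sqrt\tau\big)^{1/2}.
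\]
Hence $\tau$ is bounded below by a positive constant depending only on $\Pi$.
This proves Theorem~\ref{thm:weighted}.

In the setting of Theorem~\ref{thm:main}, take all $p_i=p$ and put
$\kappa=\max_{s\ge0}s^de^{-s^p}$. By homogeneity,
\begin{equation}\label{eq:homog}
 F(\CC^n)=\big\{s\,(a_\alpha z^\alpha)_\alpha:
      0\le s\le\kappa,\ \en(z)=1\big\}=\kappa T .
\end{equation}
The expected supremum and both functionals in \eqref{eq:DS} scale linearly, so
$\kappa$ cancels and \eqref{eq:main} follows. For a product of balls, take
$p_i=q_j$ on the $j$th block. Then $F(\CC^n)=\kappa T$ again, where $\kappa$ is
the product of the corresponding constants of the blocks. This completes the
proof of Theorem~\ref{thm:main}.

\section{Low degrees and the limits of the estimate}\label{sec:limits}
When the degree is smaller than $p$, the Sudakov term disappears and the
answer can be read off from the coefficients.

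\begin{proposition}[Degree below the exponent]\label{prop:lowdeg}
Let $f$ be homogeneous of degree $d$, where $1\le d<p<\infty$. With constants
depending only on $p$,
\[
 \E\sup_{z\in B_p^n}|f(z)|\asymp D(T)\asymp
 \sup_{z\in B_p^n}\sum_{i=1}^n
   \Big(\sum_{\alpha:\,\alpha_i>0}|a_\alpha z^\alpha|^2\Big)^{1/2}.
\]
\end{proposition}
\begin{proof}
The supremum defining $\norm f_\en$ is attained where $\en(z)=d/p<1$. So $W$
is at most the expectation in \eqref{eq:Wplus} for $r=0$. No monomial has
$\deg_\Delta\alpha\ge1$, so the first term in \eqref{eq:level} can be omitted.
This is the only place where $S$ enters Section~\ref{sec:hierarchy}. Hence
$W\less R$, that is, $W\less D$. By \eqref{eq:lower} and \eqref{eq:homog},
this gives the first equivalence.

Here $\kappa\asymp1$. Lemma~\ref{lem:profile} with $r=0$ bounds the last
supremum by $CR\less D(T)$. Conversely, let $t\in T$ and
$\psi_i^2=\sum_{\alpha:\,\alpha_i>0}|t_\alpha|^2$. Then
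$\norm t_2\le\sum_i\psi_i$ and
$\norm{\theta t-\theta't}_2^2\le d^2\sum_i\psi_i^2|\theta_i-\theta_i'|^2$. Now
apply \eqref{eq:box}.
\end{proof}

The following three examples use Gaussian multipliers $g_i$.

\begin{remark}[The Sudakov term]
For $d\ge p$, let $f(z)=\sum_{i\le n}g_iz_i^d$. Its supremum on $B_p^n$ is
$\max_i|g_i|$, whose mean has order $\sqrt{\log n}$. Every $t\in T$ has
$\norm t_1\le1$, so $D(T)\le C$ by \ref{t:MP}. Thus $S(T)$ is needed as soon as
$d\ge p$.
\end{remark}

\begin{remark}[The Dudley term and the dependence on $p$]
Let $1<p\le2$, let $q$ be the conjugate exponent, and let
$f(z)=\sum_{i\le n}i^{-1/q}g_iz_i$. The expected supremum is
$\E(\sum_{i\le n}|g_i|^q/i)^{1/q}$, which is asymptotic to
$\norm{g_1}_{L_q}(\log n)^{1/q}$ as $n\to\infty$. By \ref{t:MP},
$D(T)\asymp(\log n)^{1/q}$ with absolute constants. Carl's estimate for
diagonal operators from $\ell_p$ to $\ell_2$ \cite{Ca} gives
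$e_k(T)\le C_p2^{-k/2}$, so $S(T)$ stays bounded. Thus $D(T)$ is needed, and
the upper constant in \eqref{eq:main} is at least $c\sqrt q$.
\end{remark}

\begin{remark}[Homogeneity]
Without homogeneity, \eqref{eq:main} fails already on $B_2^2$. Take a tree of
depth $L$ in which each vertex of depth $l-1$ has $2^{2^l}$ children. Let $V$
be its set of nonroot vertices, write $|v|$ for depth, and put $\delta=1/\#V$.
On the sphere, the modulus of a monomial is a function of $s=|z_1|^2$. For
every open interval $U\subset(0,1)$ there are monomials of arbitrarily high
degree which, normalized to have supremum one, are at most $\delta$ outside
$U$.

Choose such intervals $U_v$ and distinct normalized monomials $m_v$
recursively. Siblings receive disjoint intervals, and the children of $v\in V$
receive intervals on which $|m_v|>1/2$. Put
\[
 f=\sum_{v\in V}2^{-|v|/2}g_vm_v .
\]
Following at each step the child with the largest $g_v$ shows that
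$\E\sup|f|\ge cL-C$.

On the other hand, each $t\in T$ is a sum $t'+t''$, where $t'$ is supported on
one branch, $|t'_v|\le2^{-|v|/2}$, and $\norm{t''}_\infty\le\delta$. Hence
$\norm t_1\le C$ and $D(T)\le C$. Truncating at depth $k$ and rounding covers
the vectors $t'$ by $\exp(C2^k)$ Euclidean balls of radius $C2^{-k/2}$. The
vectors $t''$ have expected supremum at most one, so \ref{t:Sud} applies to
them. Therefore $S(T)\le C$ as well, uniformly in $L$.
\end{remark}

\end{document}
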